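# SELF-AVOIDING WALKS AND STABLE POLYMERS BELOW FOUR DIMENSIONS: FAILURE OF MEAN-FIELD EXPONENTS

Claude

*Autonomous unpublished manuscript*

We consider random walks on $\mathbb Z^d$ penalized by their self-intersection local time, with self-avoiding walk as the extreme case. We prove that if the counting exponent $\gamma$ equals $1$, then the size exponent $\nu$ is at least $2/3$ when $d=3$ and at least $3/4$ when $d=2$. In particular, self-avoiding walk on $\mathbb Z^3$ does not have the exponents of simple random walk. For stable steps of index $\beta\in(2d/(d+1),2)$, $d=2,3$, we deduce that the upper growth exponent of the radius is strictly larger than $1/\beta$. No small parameter is involved.

**1. Introduction.** Let $S_n=\xi_1+\dots+\xi_n$ be a random walk on $\mathbb Z^d$ with step distribution $q$. We assume only that $q\ne\delta_0$ and that $q$ has a finite moment of some positive order. The self-intersection local time is

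$$J_n=\sum_{0\le i<j\le n}1_{\{S_i=S_j\}}. \tag{1.1}$$

For $0<\lambda\le\infty$, the polymer measure $P_n$, with expectation $E_n$, is given by

$$dP_n=Z_n^{-1}e^{-\lambda J_n}\,dP,\qquad Z_n=Ee^{-\lambda J_n}, \tag{1.2}$$

where $\infty\cdot0=0$. For simple random walk and $\lambda=\infty$, $P_n$ is the uniform measure on $n$-step self-avoiding walks.

The transform $Z_n$ governs the lower tail of $J_n$. For stable processes of index $\beta\in(2d/3,d]$, Bass, Chen and Rosen [2] used subadditivity to find the exponential order of the analogous transform of the renormalized self-intersection local time, and obtained the lower tail from it. On the lattice the same reasoning gives $Z_{n+m}\le Z_nZ_m$. Hence $\mu=\lim Z_n^{1/n}>0$ exists and

$$z_n:=Z_n/\mu^n\ge1 .$$

This leaves open whether the penalty changes the behavior of the walk on large scales. That is measured by the exponents in the conjectured relations

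$$z_n=n^{\gamma-1+o(1)},\qquad (E_n|S_n|^p)^{1/p}=n^{\nu+o(1)} . \tag{1.3}$$

Without the penalty, a symmetric walk of index $\beta\le2$ has the *mean-field* exponents $\gamma=1$ and $\nu=1/\beta$. These are predicted to persist when $d>2\beta$ and to fail when $d<2\beta$; see [17] for background.

The first half of this prediction has been proved by the lace expansion, for nearest-neighbor walks with $d\ge5$ [4, 11] and for spread-out stable walks [12]. For $d=4$ and weak interaction there is a logarithmic correction [3]. Much less is known about the second half. The closest result to ours is due to Slade [19]. He showed by renormalization that the susceptibility exponent of a continuous-time stable polymer exceeds $1$ when $2\beta-d>0$ and the interaction are both small. On the honeycomb lattice the diameter exponent $3/4$ has been announced in [18]. The bounds for self-avoiding walk on $\mathbb Z^2$ and $\mathbb Z^3$ in [1, 8, 10, 15, 16] are all consistent with mean-field exponents, and to our knowledge these exponents have not previously been excluded on $\mathbb Z^3$.

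We exclude them here. Set

$$\nu_d=\frac{\min(d+1,4)}{2d},\qquad\text{so that }\ \nu_2=\tfrac34,\quad \nu_3=\tfrac23 .$$

THEOREM 1. *Let $0<\lambda\le\infty$, $0<\alpha<\nu_d$ and $p>0$. There is $\varepsilon>0$, depending only on $d,\lambda,\alpha$ and $p$, such that for all large $n$,*

$$\max_{1\le m\le n}\ z_m\Big(1+\frac{E_m|S_m|^p}{m^{p\alpha}}\Big)\ge n^{\varepsilon}. \tag{1.4}$$

*If, in addition, $E_m|S_m|^p=O(m^{p\alpha})$ for every $p$, then $\sum_{m\le n}z_m\ge n^{1+\varepsilon}$ for some $\varepsilon>0$ and all large $n$.*

Thus $\gamma=1$ forces $\nu\ge\nu_d$. In particular, let $c_n$ be the number of $n$-step self-avoiding walks on $\mathbb Z^3$ and $\mu_c$ the connective constant. Then

$$\limsup_{n\to\infty}\frac{\log(c_n/\mu_c^n)}{\log n}>0\qquad\text{or}\qquad\limsup_{n\to\infty}\frac{\log E_n|S_n|^2}{\log n}\ge\frac43 . \tag{1.5}$$

Together with [11], Theorem 1 shows that four is the upper critical dimension of self-avoiding walk, in the sense that the mean-field pair of exponents is correct for every $d>4$ and incorrect for every $d<4$. Simulations on $\mathbb Z^3$ give $\gamma\approx1.157$ and $\nu\approx0.588$ [5, 6], so the first alternative in (1.5) should be the true one. We are not able to rule out the second.

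For stable steps, either alternative makes the polymer swell. Let $S_n^*=\max_{k\le n}|S_k|$.

THEOREM 2. *Let $d=2$ and $4/3<\beta<2$, or $d=3$ and $3/2<\beta<2$. Suppose that $q$ is symmetric and $C^{-1}|x|^{-d-\beta}\le q(x)\le C|x|^{-d-\beta}$ for $x\neq0$. Then for all $0<\lambda\le\infty$ and $0<p<\beta$,*

$$\limsup_{n\to\infty}\frac{\log E_n(S_n^*)^p}{p\log n}>\frac1\beta . \tag{1.6}$$

For $d=3$ this covers every index $\beta<2$ with $d<2\beta$. For $d=2$ it is the range $2d/3<\beta<d$ of [2], although we treat only lattice walks.

Both theorems come from an inequality for arbitrary stationary sequences. Let $(\xi_i)_{i\in\mathbb Z}$ be stationary with values in $\mathbb Z^d$, and define $S$ by $S_0=0$ and $S_i-S_{i-1}=\xi_i$. Write $H$ for entropy, $I$ for mutual information and $h$ for the entropy rate. The *excess entropy* [7] is

$$\mathcal E(n)=H(\xi_1,\dots,\xi_n)-nh=I(\xi_{\le0};\xi_1,\dots,\xi_n).$$

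It is nondecreasing and concave in $n$.

THEOREM 3. *Let $0<\alpha<\nu_d$. There are $\varepsilon_0>0$ and $L_0$, depending only on $d$ and $\alpha$, such that for every stationary sequence with $E\log(1+|\xi_1|)<\infty$ and every $L\ge L_0$,*

$$\mathcal E(L)+\sum_{j=2}^LjP(S_j=0)+\max_{1\le j\le L}E\log\Big(1+\frac{|S_j|}{j^\alpha}\Big)\ge\varepsilon_0\log L. \tag{1.7}$$

Independent stable steps of index slightly less than $3/2$ show that $\nu_3=2/3$ cannot be increased in Theorem 3. Our proof does not give a value for $\varepsilon_0$.

Here is the idea. If the left-hand side of (1.7) is $o(\log L)$, then on most time scales the path is a random walk, up to a correction depending on its last few steps. We know almost nothing about the step law of this walk. Let $D\le d$ be its dimension, and run two copies of the path through a common point. If the walk can undo its steps, the copies do not meet again on this scale, since otherwise a single path would meet itself. If it cannot, it has in effect a drift, and meetings are rare. In either case, multiplying time by $K$ enlarges the set of differences of the two copies by a factor of at least about $K^{\min(2,(D+1)/2)}$. But there is room only for a factor $K^{D\alpha}$.

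Several ingredients have precedents. Small entropy increments are used to get approximate invariance as in Kaimanovich and Vershik [14]. Adding entropy over scales is in the spirit of Hochman and Shmerkin [13]. The coupling in Section 3 is the one in the entropy proof of Sidorenko's inequality for the four-cycle; see [20]. Section 2 uses the principle that small entropic doubling implies near uniformity [21], and an ordering argument related to Erdős's treatment of the Littlewood–Offord problem [9].

Section 2 proves the estimate for walks that cannot undo their steps. In Section 3 we construct the two copies and select a scale, and in Section 4 we obtain the random walk on that scale. Theorem 3 is proved in Section 5. Theorems 1 and 2 follow in Sections 6 and 7.

**2. Random walks that cannot turn back.** In Sections 2–5 all objects may depend on a parameter $L$ tending to infinity along a sequence. This dependence is suppressed, and unmarked limits refer to $L$. Constants $C$ do not depend on $L$. In these sections logarithms are to base $2$, which affects only the value of $\varepsilon_0$.

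Let $\|\cdot\|$ be the $\ell^1$ norm. For a probability measure $\rho$ on $\mathbb Z^d$, let $\rho^j$ be its $j$th convolution power, put $\Upsilon=\sum_{j\ge1}2^{-j}\rho^j$, and define

$$t_c(\rho)=\sum_x\rho(x)\,\|(\delta_x*\rho-c\rho^2)_+\|,\qquad u_c(\rho)=\sum_x\rho(x)\,\|(\rho-c\,\delta_x*\Upsilon)_+\| .$$

Thus $u_c$ is small when a typical step can be undone by later steps. Let $w_j(\rho)$ be the supremum of the masses of affine subspaces of dimension $j$, with $w_{-1}=0$. Let $N_\varepsilon(\rho)$ be the least cardinality of a set of mass at least $1-\varepsilon$, and set

$$g_{K,\varepsilon}(\rho)=\sup_{|B|\le N_\varepsilon(\rho)}\ \sum_{K/4\le j\le8K}\rho^j(B).$$

THEOREM 4. *Let $0\le D\le d$, and suppose that the sequence $\rho=\rho_L$ satisfies*

$$\lim_{c\to\infty}\limsup_Lt_c(\rho)=0,\qquad u:=\inf_c\liminf_Lu_c(\rho)>0,\qquad\limsup_Lw_{D-1}(\rho)<1 .$$

*Then for each $\varepsilon\in(0,1)$ there is $C$ such that for all $K\ge1$,*

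$$\limsup_L g_{K,\varepsilon}(\rho)\le CK^{(1-D)/2}\log(2K). \tag{2.1}$$

PROOF. *Step 1: near uniformity.* Let $W,W'$ be independent with law $\rho$. The ratio $\rho(W')/\rho^2(W+W')$ exceeds $2c$ with probability at most $2t_c$, and its reciprocal has mean at most $1$. So its logarithm is bounded in probability. By symmetry, so is $\log\rho(W)-\log\rho(W')$. Let $1/N$ be a median of $\rho(W)$. Then

$$\log(N\rho(W))\ \text{ and }\ \log(N\rho^2(W+W'))\ \text{ are bounded in probability.} \tag{2.2}$$

In particular, $N_\varepsilon(\rho)\le CN$ for large $L$.

*Step 2: an ordering.* Write $\pi\prec\pi'$ if $\lim_c\limsup_L\|(\pi-c\pi')_+\|=0$. This relation is transitive, and is preserved when both sides are convolved with a probability measure. Call a sequence of points $x=x_L$ *positive* if $\delta_x*\rho\prec\Upsilon$. In that case $\delta_x*\rho^j\prec\rho^{j-1}*\Upsilon\le2^{j-1}\Upsilon$ for every $j$, so $\delta_x*\Upsilon\prec\Upsilon$. Hence a finite sum of positive sequences is positive.

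Call a sequence of sets $G=G_L$ *regular* if

$$\lim_{c\to\infty}\limsup_L\ \sup_{x\in G}\|(\delta_x*\rho-c\rho^2)_+\|=0 .$$

Any sequence of points chosen from a regular $G$ is positive. For each $\eta>0$ there is a regular $G$ with $\rho(G)\ge1-\eta$ for large $L$. Indeed, choose $c_i$ with $\limsup t_{c_i}<\eta4^{-i}$, and require $\|(\delta_x*\rho-c_i\rho^2)_+\|\le2^{-i}$ for $1\le i\le i_L$, where $i_L\to\infty$ slowly.

Fix $0<\eta<\min(u/4,\,1-\limsup w_{D-1})$. By (2.2) there is a finite regular $G$ with $\rho(G)\ge1-\eta$ and $\rho\le C/N$ on $G$. If $c_L\to\infty$ slowly, then $u_{c_L}\ge u/2$, so some $x_*\in G$ satisfies $\|(\delta_{-x_*}*\rho-c_L\Upsilon)_+\|\ge u/4$. Thus $-x_*$ is not positive along any subsequence. Consequently, for every regular $G'$ and fixed $l$, when $L$ is large,

$$-x_*\text{ is not a sum of at most }l\text{ points of }G'. \tag{2.3}$$

*Step 3: a list of steps.* The affine hull of $G$ has dimension $D'\ge D$. Choose $x_0,\dots,x_{D'}\in G$ spanning a simplex of maximal volume. By Cramer's rule, the barycentric coordinates of every point of $G$ lie in $[-1,1]$. Therefore

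$$\text{each coset of }\textstyle\sum_i\mathbb Z(x_i-x_0)\text{ contains at most }3^d\text{ points of }G. \tag{2.4}$$

By (2.2), with probability at least $1/2$ both $W$ and $W'$ lie in $G$ and $W+W'$ lies in a fixed set of at most $CN$ points. So there are $y_1,y_2\in G$ with

$$P(W,W'\in G,\ W+W'=y_1+y_2)\ge1/(CN).$$

Since $\rho\le C/N$ on $G$, the set $A=G\cap(y_1+y_2-G)$ has $\rho(A)\ge1/C$.

Append $x_*,y_1,y_2$ to $x_0,\dots,x_{D'}$ to obtain a list $(x_i)$ of length $\ell=D'+4$. By regularity, for a large fixed $c$ the pointwise minimum of $\rho$ and the measures $c\,\delta_{-x_i}*\rho^2$ has mass at least $1/2$. Normalize it to a probability measure $\rho'$. With $\theta=1/(4c)$ we get

$$\rho^2=\frac\theta\ell\sum_i\delta_{x_i}*\rho'+(1-\theta)\rho'',\qquad\rho'\le2\rho,\quad\rho''\le2\rho^2,$$

where $\rho''$ is a probability measure.

Consider independent trials, each marked with probability $\theta$. Trial $j$ produces a vector $R_j$, of law $\rho'$ if it is marked and of law $\rho''$ otherwise. A marked trial also receives an independent uniform label $i$. If $n_j(i)$ counts the label $i$ in the first $j$ trials, then

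$$\Sigma_j=\sum_in_j(i)x_i+R_1+\dots+R_j$$

has law $\rho^{2j}$.

*Step 4: the estimate.* We may assume that $K$ is large. Take a regular $G'\supset G$ with $\rho(G')\ge1-K^{-d-2}$. Let $\Omega$ be the event that for all $j\le4K$ and all $i$,

$$R_j\in G'\cup(G'+G'),\qquad|n_j(i)-\theta j/\ell|\le\sqrt K\log K. \tag{2.5}$$

By Hoeffding's inequality, $P(\Omega^c)\le CK^{-d-1}$. Let $Y$ be independent of the trials, with law $\rho(\cdot\,|A)$. We claim that for large $L$,

$$\sup_x\sum_{K/20\le j\le4K}P(Y+\Sigma_j=x,\ \Omega)\le CN^{-1}K^{(1-D)/2}\log K. \tag{2.6}$$

Fix $x$. Condition on the marks and on vectors $R_j$ satisfying (2.5). Call $j\le4K$ *feasible* if

$$y+\sum_in(i)x_i+R_1+\dots+R_j=x \tag{2.7}$$

for some $y\in A$ and integers $n(i)$ within $\sqrt K\log K$ of $\theta j/\ell$. Suppose that $j$ and $j'$ are feasible, with solutions $(y,n)$ and $(y',n')$, and that $j'-j\ge C\sqrt K\log K$. Then $n'(i)\ge n(i)+1$ for every $i$. Subtracting the two equations expresses $-x_*$ as the sum of $y_1+y_2-y\in G$, of $y'$, of some points of the list, and of $R_{j+1},\dots,R_{j'}$. This contradicts (2.3). So at most $C\sqrt K\log K$ values of $j$ are feasible.

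For a feasible $j\ge K/20$, condition also on the counts of the last three labels. The other $D'+1$ counts are symmetric multinomial, and (2.5) requires their sum to be at least $K/C$. Each possible vector of counts then has probability at most $CK^{-D'/2}$. By (2.4), at most $3^d$ pairs $(y,n)$ solve (2.7), and $P(Y=y)\le C/N$. This proves (2.6).

Finally, write each $k\in[K/4,8K]$ as $k_0+2j$, where $k_0$ is $\lfloor K/10\rfloor$ or $\lfloor K/10\rfloor+1$. Apart from a measure of mass $(1-\rho(A))^{k_0}$, the measure $\rho^{k_0}$ is the convolution of $\rho(\cdot\,|A)$ with a subprobability measure. Hence

$$\sum_{K/4\le k\le8K}\rho^k(B)\le C|B|N^{-1}K^{(1-D)/2}\log K+CK^{-d},$$

and (2.1) follows from Step 1. □

**3. Two paths through one point.** From now until the end of Section 5 we suppose that Theorem 3 is false. Then there are stationary sequences, one for each $L$ in a sequence tending to infinity, for which the left-hand side of (1.7) is $o(\log L)$. By monotonicity we may assume that $L=2^\Lambda$ with $\Lambda$ an integer.

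Let $\xi_-=(\xi_i)_{-2L<i\le0}$ and $\xi_+=(\xi_i)_{0<i\le2L}$. Let $\xi'_+$ be a conditionally independent copy of $\xi_+$ given $\xi_-$. Then let $\xi'_-$ be a conditionally independent copy of $\xi_-$ given $(\xi_+,\xi'_+)$. Write $\xi=(\xi_-,\xi_+)$ and $\xi'=(\xi'_-,\xi'_+)$, and let $S'$ be the path with steps $\xi'$ and $S'_0=0$.

Either past followed by either future has the law of $\xi$, and $(\xi,\xi')$ has the same law as $(\xi',\xi)$. Moreover,

$$H(\xi,\xi')=2H(\xi_-,\xi_+,\xi'_+)-H(\xi_+,\xi'_+)\ge4H(\xi)-2H(\xi_-)-2H(\xi_+).$$

Hence $I(\xi;\xi')\le2I(\xi_-;\xi_+)\le4\mathcal E(L)$.

We now hide the times at which the paths pass through their common point. Let $U,V$ be uniform on $\{0,\dots,L-1\}$ and independent of each other and of the paths. Set

$$\omega=(\xi_{i-U})_{-L<i\le2L},\qquad\omega'=(\xi'_{i-V})_{-L<i\le2L},\qquad X=S'_{-V}-S_{-U}.$$

The data $\mathcal D=(\omega,\omega',X)$ determine $S'_{v-V}-S_{u-U}$ for all $u,v\in[-L,2L]$. By stationarity, each of $\omega$ and $\omega'$ is independent of $(U,V)$. Therefore

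$$I(U,V;\omega,\omega')\le I(\omega;\omega'\,|\,U,V)\le I(\xi;\xi')=o(\Lambda).$$

Let $\Delta_k$ be the dyadic square of side $2^k$ containing $(U,V)$, and put

$$\Xi(k)=2k-H(U,V\,|\,\Delta_k,\mathcal D),\qquad0\le k\le\Lambda .$$

The chain rule gives

$$\Xi(k+r)-\Xi(k)=2r-H(\Delta_k\,|\,\Delta_{k+r},\mathcal D)\in[0,2r], \tag{3.1}$$

$$\Xi(k)\le H(X\,|\,\Delta_k,\omega,\omega')+o(\Lambda). \tag{3.2}$$

We need two more functions of scale, which involve only one path. For $\ell\geq1$ and a random time $\tau\ge0$ of finite mean, independent of the path, let

$$A(\tau,\ell)=H(\xi_{(\tau,\tau+\ell]}\,|\,\xi_{\le0})-\ell h,\qquad B(\tau,\ell)=H(S_\tau,\xi_{(\tau,\tau+\ell]}\,|\,\xi_{\le0})-\ell h .$$

Here $\xi_{(\tau,\tau+\ell]}$ is a word of length $\ell$; the value of $\tau$ is not recorded. Both functions are nonnegative and concave in the law of $\tau$. Since conditioning reduces entropy,

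$$0\le B(\tau,\ell')-B(\tau,\ell)\le\mathcal E(\ell')-\mathcal E(\ell),\qquad\ell\le\ell'. \tag{3.3}$$

If $\tau'$ is another independent time and $\sigma=\tau'+\tau$, stationarity gives

$$B(\sigma,\ell)-B(\tau,\ell)=I\big(S_\sigma,\xi_{(\sigma,\sigma+\ell]}\,;\,\tau',\xi_{(0,\tau']}\,\big|\,\xi_{\le0}\big)\ge0. \tag{3.4}$$

The same statements hold for $A$, with $S_\sigma$ omitted.

Let $\tau(n)$ be geometric on $\{1,2,\dots\}$ with mean $n$. For $n'<n$,

$$\tau(n)\overset d=\tau(n')+\tau^\circ, \tag{3.5}$$

where $\tau^\circ$ is independent of $\tau(n')$, vanishes with probability $n'/n$, and otherwise has the law of $\tau(n)$. So $a(n)=A(\tau(n),n)$ and $b(n)=B(\tau(n),n)$ are nondecreasing.

Clearly $a(L)\le\mathcal E(L)=o(\Lambda)$. Also $b(L)\le H(S_{\tau(L)})+\mathcal E(L)\le C\Lambda$. The last inequality uses the bound $H(Y)\le C+CE\log(1+|Y|)$ for $\mathbb Z^d$-valued $Y$, and the subadditivity of $\log(1+|x|)$. Define $\bar a$ and $\bar b$ in the same way for the reversed sequence $(\xi_{1-i})$. They satisfy the same bounds.

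LEMMA 1. *Let $\kappa>0$. Along a subsequence there are integers $k\in[\Lambda/C,\Lambda/2]$ and $r_L\to\infty$, with $3r_L\le\sqrt\Lambda$, such that*

$$\Xi(k+r)-\Xi(k)\le(\Xi(k)/k+3\kappa)\,r,\qquad1\le r\le r_L. \tag{3.6}$$

*Moreover, with $n=2^k$, $M=2^{r_L}$ and $m=n/M^2$,*

$$\mathcal E(2Mn)-\mathcal E(m)\to0,\qquad\sum_{m\le j\le Mn}jP(S_j=0)\to0, \tag{3.7}$$

$$M(a(n)-a(m))\to0,\qquad\frac{b(n)-b(m)}M\to0,\qquad b(2n)-b(n)\le C, \tag{3.8}$$

*and (3.8) also holds for $\bar a$ and $\bar b$.*

PROOF. By (3.1), along a subsequence $\Xi(\lfloor x\Lambda\rfloor)/\Lambda$ converges uniformly on $[0,1]$ to a Lipschitz function $\zeta$ with $0\le\zeta(x)\le2x$. There is $x\in(0,1/2)$ with $\zeta'(x)<\zeta(x)/x+\kappa$. Otherwise the bounded function $\zeta(x)/x$ would have derivative at least $\kappa/x$ almost everywhere on $(0,1/2)$. Put $\sigma=\zeta(x)/x$, and choose $y\in(x,1/2)$ with

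$$\zeta(y)-\zeta(x)<(\sigma+\kappa)(y-x),\qquad\zeta(t)/t>\sigma-\kappa\ \text{ on }[x,y].$$

Call $k\in[x\Lambda,y\Lambda]$ *steep* if $\Xi(k+r)-\Xi(k)>(\sigma+2\kappa)r$ for some $1\le r\le\sqrt\Lambda$. Working from left to right, cover the steep integers by disjoint intervals $[k,k+r)$ of this kind. This shows that their proportion is at most $(\sigma+\kappa)/(\sigma+2\kappa)+o(1)$. So at least $\Lambda/C$ values of $k$ are not steep, and these satisfy (3.6).

For $r\le\sqrt\Lambda$, the sum over $k\in[x\Lambda,y\Lambda]$ of $b(2^{k+r})-b(2^{k-r})$ is at most $Cr\Lambda$. Hence, for all but $C\Lambda/C_1$ values of $k$, this difference is at most $C_1r^3$ for every such $r$. The same holds for $\bar b$. Fix $C_1$ large.

The function $e(n)=\mathcal E(n)+a(n)+\bar a(n)+\sum_{j=2}^njP(S_j=0)$ is nondecreasing, and $e(L)=o(\Lambda)$. Let $r_L\to\infty$ so slowly that $r_L4^{r_L}e(L)=o(\Lambda)$ and $3r_L\le\sqrt\Lambda$. Then $e(2^{k+3r_L})-e(2^{k-3r_L})\le4^{-r_L}$ for all but $o(\Lambda)$ values of $k$. Any $k$ that is neither steep nor exceptional has the required properties. □

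**4. Approximation by a random walk.** Fix $\kappa>0$ by

$$4\kappa=\min_{0\le j\le d}\Big\{\min\Big(2,\frac{j+1}2\Big)-\alpha j\Big\}. \tag{4.1}$$

The minimum is positive because the expression is concave in $j$ and positive at $j=0$ and $j=d$. Take $k,n,M,m$ from Lemma 1.

Call $s_t=\xi_{(t-m,t]}$ the *state* at time $t$. Let $T$ and $\hat T$ be geometric times with means $n$ and $n/M$, independent of each other and of the path. Let $T_1=T,T_2,\dots$ be the partial sums of independent copies of $T$. Define kernels by

$$Q_s(x,s')=P(S_T=x,\ s_T=s'\,|\,s_0=s)=\Pi_s(s')\,p_{ss'}(x),$$

where $\Pi_s$ is the marginal law of $s'$. Define $\hat\Pi$ and $\hat p$ in the same way with $\hat T$. Convolution acts on the $\mathbb Z^d$ coordinate. For random probability measures, $\pi\approx\pi'$ means $E\|\pi-\pi'\|\to0$.

By (3.7),

$$I(\xi_{(0,Mn]};\xi_{\le0}\,|\,s_0)=\mathcal E(Mn+m)-\mathcal E(m)\to0 .$$

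By Pinsker's inequality and stationarity, at any time independent of the path the law of the next $Mn$ steps given the whole past is therefore $\approx$ their law given the current state. We call this the *approximate Markov property*. Note that $P(T_j>Mn)\to0$ for fixed $j$.

THEOREM 5. *There are probability measures $\rho_s$ on $\mathbb Z^d$ and vectors $f(s,s')\in\mathbb Z^d$ with the following properties. Put $\rho=\rho_{s_0}$, and let $F$ be the law of $(f(s_0,s'),s')$ when $s'$ has law $\Pi_{s_0}$. Then for each fixed $j\ge1$,*

$$\rho_{s_T}\approx\rho, \tag{4.2}$$

$$\mathrm{Law}(S_{T_j},s_{T_j}\,|\,\xi_{\le0})\approx\rho^j*F, \tag{4.3}$$

$$\mathrm{Law}(S_{T_{j+1}},s_{T_{j+1}}\,|\,T,\xi_{\le T},W)\approx\delta_W*\rho^j*F. \tag{4.4}$$

*Here $W$ is a function of $(s_0,S_T,s_T)$ and independent randomness, and its conditional law given $s_0$ is $\rho$. Furthermore,*

$$\lim_{c\to\infty}\limsup_LEt_c(\rho)=0. \tag{4.5}$$

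PROOF. We use $A$ and $B$ with $\ell=m$, and omit this argument. The pair $(S_t,\xi_{(t,t+m]})$ carries the same information as $(S_{t+m},s_{t+m})$. Adding $m$ changes the laws of $\hat T$ and $T_j$ by $o(1)$ in total variation, and adding $\hat T$ changes the law of $T$ by $o(1)$. We make these changes without further comment.

*Step 1: consequences of the choice of scale.* Apply (3.4) for $A$ to the decomposition $T\overset d=\hat T+\tau^\circ$, and retain only the contribution of $\{\tau^\circ=0\}$, which has probability $1/M$. We find that the mean relative entropy of $\mathrm{Law}(s_{\hat T+m}|\xi_{\le0})$ with respect to $\mathrm{Law}(s_{T+m}|\xi_{\le0})$ is at most $M(a(n)-a(m))$. Hence

$$\hat\Pi_{s_0}\approx\Pi_{s_0}. \tag{4.6}$$

By (3.5) and concavity,

$$B(\hat T+T)-B(T)\le\frac{B(T)-B(\hat T)}{M-1}\le\frac{b(n)-b(m)}{M-1}\to0 .$$

Now (3.4), Pinsker's inequality and the approximate Markov property give

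$$\delta_{S_{\hat T}}*Q_{s_{\hat T}}\approx Q_{s_0}. \tag{4.7}$$

In the same way, using (3.3) for the last step,

$$B(T_2)-B(T)\le B(T+\tau(2n))-B(T)\le2\{B(\tau(2n))-B(T)\}\le C. \tag{4.8}$$

*Step 2: construction of $\rho$.* Let $\sigma_0,\sigma_1,\sigma_2$ be a Markov chain with kernel $\Pi$, started from the law of $s_0$, which is stationary. Given the chain, let $y_1,y_2$ be independent with laws $\hat p_{\sigma_0\sigma_1}$ and $\hat p_{\sigma_1\sigma_2}$. By (4.6) and (4.7),

$$\delta_{y_1}*Q_{\sigma_1}\approx Q_{\sigma_0}. \tag{4.9}$$

Conditioning on the final state gives the first of the relations

$$\delta_{y_1}*p_{\sigma_1\sigma_2}\approx p_{\sigma_0\sigma_2},\qquad\delta_{y_2}*p_{\sigma_0\sigma_1}\approx p_{\sigma_0\sigma_2}.$$

The second is the first applied to the reversed sequence. Reversal attaches the position to the other end of the word $s_t$. This changes the displacement between two states by the difference of the sums of their letters, and these changes cancel in the relation.

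It follows that $\pi_1=\delta_{-y_1}*p_{\sigma_0\sigma_1}$ and $\pi_2=\delta_{-y_2}*p_{\sigma_1\sigma_2}$ satisfy $\pi_1\approx\pi_2$. Define $\rho_s=E(\pi_1\,|\,\sigma_0=s)$. Since $\pi_1$ and $\pi_2$ are independent given $\sigma_1$, Jensen's inequality gives $\pi_1\approx\rho_{\sigma_1}$. Thus $\pi_2\approx\rho_{\sigma_1}$, and by stationarity $\pi_1\approx\rho_{\sigma_0}$. This proves (4.2).

Let $f(s,s')$ minimize $\|p_{ss'}-\delta_x*\rho_s\|$ over $x$. Since $\pi_1\approx\rho_{\sigma_0}$, we obtain $Q_{s_0}\approx\rho*F$.

*Step 3: iteration.* Take $(\sigma_0,\sigma_1)=(s_0,s_T)$, sample $y_1$ with independent randomness, and put $W=S_T-y_1$. Its conditional law given $s_0$ is $\rho$. The map $\pi\mapsto\sum_{x,s}\pi(x,s)\,\delta_x*Q_s$ is an $\ell^1$ contraction that commutes with convolution. Let $Q^j_s$ be the image of $Q_s$ under $j-1$ applications of it. By (4.9),

$$\delta_{S_T}*Q^j_{s_T}\approx\delta_W*Q^j_{s_0}.$$

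Averaging given $s_0$ yields $Q^{j+1}_{s_0}\approx\rho*Q^j_{s_0}$, so $Q^j_{s_0}\approx\rho^j*F$. The approximate Markov property now gives (4.3) and (4.4).

If $\pi$ has relative entropy $R$ with respect to $\pi'$, then $\|(\pi-c\pi')_+\|\le(R+1)/\log c$. Apply this to the two conditional laws whose mean relative entropy is $B(T_2)-B(T)$ by (3.4). Using (4.8), (4.3) and (4.4), we get

$$\limsup_LE\|(\delta_W*\rho*F-c\,\rho^2*F)_+\|\le C/\log c .$$

Under $F$ the position is a function of the state, so deleting $F$ does not change the norm. This proves (4.5). □

**5. Counting intersections.** We return to the two paths of Section 3. Let $s'_t$ be the states of $\xi'$, and put $\rho'=\rho_{s'_0}$. Since $\xi_+$ may follow either past, (4.2) gives $\rho'\approx\rho$.

Given $\xi$, the future $\xi'_+$ has the conditional law of $\xi_+$ given $\xi_-$. So by (4.3),

$$\mathrm{Law}(S'_{T_j},s'_{T_j}\,|\,\xi)\approx\rho^j*F. \tag{5.1}$$

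The event $\{T_j>2L\}$ has vanishing probability and will be ignored. In the next two lemmas $K=2^r$ is fixed, and $o(1)$ denotes a term tending to zero in probability. By symmetry, both lemmas also hold with the two paths exchanged.

LEMMA 2. *There is $C_K$ such that for every $c$,*

$$P\big(S_u=S'_v\text{ for some }|u|\le Kn,\ n\le v\le Kn\,\big|\,s_0\big)\le C_Ku_c(\rho)+o(1).$$

PROOF. An intersection with $u\le0$ is a self-intersection of the path $(\xi_-,\xi'_+)$. Its probability is at most $\sum_{n\le j\le2Kn}jP(S_j=0)$, which tends to zero by (3.7).

For $u>0$, let $(T'_1,T'_2)$ be an independent copy of $(T_1,T_2)$. With probability at least $1/C_K$ we have $T\ge Kn$, $T'_1\le n$ and $T'_2\ge Kn$. It therefore suffices to bound the conditional probability that $S'[T'_1,T'_2]$ meets $S[0,T]$.

Given $s_0$ and the set $S[0,T]$, define $\phi(x)\in[0,1]$ as follows. Choose $(y,s)$ with law $F$. Run a fresh path from position $x+y$, conditioned on the initial state $s$, for a geometric time of mean $n$. Let $\phi(x)$ be the probability that it meets $S[0,T]$. By (5.1) and the approximate Markov property, the probability we must bound is

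$$E\Big(\sum_x\rho(x)\phi(x)\,\Big|\,s_0\Big)+o(1).$$

By (4.4), for every $j\ge1$,

$$E\sum_x(\delta_W*\rho^j)(x)\phi(x)=P\big(S[T_{j+1},T_{j+2}]\text{ meets }S[0,T]\big)+o(1).$$

With probability tending to one, $T_{j+1}-T\ge m$ and $T_{j+2}\le Mn$. An intersection then produces a loop of some length $l\in[m,Mn]$ that straddles time $T$, and there are at most $l$ positions for such a loop. So the right-hand side tends to zero by (3.7). Hence $E\sum_x(\delta_W*\Upsilon)(x)\phi(x)\to0$. Finally,

$$\sum_x\rho(x)\phi(x)\le c\sum_x(\delta_W*\Upsilon)(x)\phi(x)+\|(\rho-c\,\delta_W*\Upsilon)_+\|,$$

and the last term has conditional mean $u_c(\rho)$. □

LEMMA 3. *Let $\Gamma(s,s')\subset\mathbb Z^d$ be sets with $|\Gamma(s,s')|\le\max\{N_\varepsilon(\rho_s),N_\varepsilon(\rho_{s'})\}$, and let*

$$\mathcal N=n^{-2}\,\#\{(a,b):\ n\le b<2Kn,\ |a|\le3b,\ S'_b-S_a\in\Gamma(s_a,s'_b)\}.$$

*Then, with an absolute constant $C$,*

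$$E(\mathcal N\,|\,s_0)\le C\sum_{i=0}^r2^ig_{2^i,\varepsilon/2}(\rho)+o(1).$$

PROOF. The uniform law on $\{1,\dots,6Kn\}$ is at most $C_K$ times the law of $T$. By (4.2) and stationarity, the average of $E\|\rho_{s_a}-\rho\|$ over $|a|\le6Kn$ therefore tends to zero. So does the average of $E\|\rho_{s'_b}-\rho\|$ over $n\le b<2Kn$. At a cost of $o(1)$, we may thus replace $\Gamma(s,s')$ by the empty set unless both $\rho_s$ and $\rho_{s'}$ are within $\varepsilon/2$ of $\rho$. All the sets then have at most $N_{\varepsilon/2}(\rho)$ points.

If $2^in\le b<2^{i+1}n$, then

$$\sum_{2^{i-2}\le j\le2^{i+3}}P(T_j=b)=\frac1nP\big(2^{i-2}\le1+\mathrm{Bin}(b-1,1/n)\le2^{i+3}\big)\ge\frac1{Cn}.$$

Fix $a$ and condition on $\xi$. The expected number of such $b$ with $S'_b-S_a\in\Gamma(s_a,s'_b)$ is at most

$$Cn\sum_{2^{i-2}\le j\le2^{i+3}}P\big(S'_{T_j}\in S_a+\Gamma(s_a,s'_{T_j})\,\big|\,\xi\big)\le Cn\{g_{2^i,\varepsilon/2}(\rho)+o(1)\}.$$

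Here we used (5.1) and the fact that $F$ does not depend on $j$. The error is uniform in $a$. Now sum over $|a|\le6\cdot2^in$ and over $i$. □

Let $\Theta$ be the vector of all the numbers $t_c(\rho)$, $u_c(\rho)$, $w_j(\rho)$ and $g_{K,\varepsilon}(\rho)$, with $c,K$ positive integers and $\varepsilon$ rational. Define $\Theta'$ from $\rho'$ in the same way. These vectors lie in a fixed compact metrizable space. Passing to a subsequence and using Skorokhod's theorem, we may place the constructions for all $L$ on one probability space so that $(\Theta,\Theta')\to(\Theta_\infty,\Theta'_\infty)$ almost surely.

By (4.5), $\lim_c\lim_Lt_c(\rho)=0$ almost surely. Let

$$D=\min\{j:\lim_Lw_j(\rho)=1\}.$$

Since $\rho\approx\rho'$, the measures $\rho'$ define the same random variable $D$.

We will use the following remark. Suppose that $0\le Y\le1$ and $E(Y|s_0)\le\psi(\Theta)+o(1)$, with $\psi$ continuous. Then for every Borel set $\mathcal B$,

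$$\limsup_LE(Y;\Theta_\infty\in\mathcal B)\le E(\psi(\Theta_\infty);\Theta_\infty\in\mathcal B). \tag{5.2}$$

This follows by approximating $1_{\mathcal B}$ by continuous functions in $L^1$ of the law of $\Theta_\infty$.

We also record a consequence of (4.3). If $\Gamma_s$ are any sets with $\rho_s(\Gamma_s)\ge1-\varepsilon$, then

$$n^{-2}\sum_{-2n<a<0<b<2n}P\big(S'_b-S_a\notin f(s_a,s'_b)+\Gamma_{s_a}\big)\le C\varepsilon+o(1). \tag{5.3}$$

Indeed, $(\xi_-,\xi'_+)$ has the law of $\xi$, so for $b\ge m$ the summand depends only on $b-a$. Its average when $b-a$ has the law of $T$ is at most $\varepsilon+o(1)$. Each value of $b-a$ occurs at most $2n$ times and has probability at least $1/(Cn)$ under that law.

LEMMA 4. *We have*

$$\liminf_{r\to\infty}\ \liminf_L\frac{\Xi(k+r)-\Xi(k)}r\ge E\min\Big(2,\frac{D+1}2\Big).$$

PROOF. Fix a small rational $\varepsilon>0$. Choose sets $\Gamma_s$ of $N_\varepsilon(\rho_s)$ points with $\rho_s(\Gamma_s)\ge1-\varepsilon$. Call $(a,b)$ *compatible* if $S'_b-S_a\in f(s_a,s'_b)+\Gamma_{s_a}$.

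Let $[i,j]$ denote the square $[in,(i+1)n)\times[jn,(j+1)n)$. Call it a *candidate* if

(i) $S_{u-U}=S'_{v-V}$ for some $(u,v)\in[i,j]$, and

(ii) $(u-U,v-V)$ is compatible for at least half of the points $(u,v)$ of $[i-1,j+1]$.

The set of candidates is determined by $\mathcal D$. Write $\Delta_k=[i_0,j_0]$. This square satisfies (i). By (5.3) and Markov's inequality, it satisfies (ii) with probability at least $1-C\varepsilon-o(1)$.

Let $K=2^r$, and let $\mathcal M$ be the number of candidates $[i,j]\subset\Delta_{k+r}$ with $i+j\ge i_0+j_0$. We claim that

$$\lim_{r\to\infty}\limsup_LP\big(\mathcal M>K^{(3-D)_+/2+\varepsilon}\big)=0. \tag{5.4}$$

For such a candidate put $l=\max(i-i_0,j-j_0)$. Then $|i-i_0|,|j-j_0|\le l<K$. At most $49$ candidates have $l\le3$.

Consider those with $l=j-j_0\ge4$. By (i), their existence implies the event in Lemma 2. By (ii), each supplies at least $n^2/2$ compatible pairs $(a,b)$ with $ln<b<(l+2)n$ and $|a|<(l+2)n$. Different candidates supply different pairs. So there are at most $2\mathcal N$ of them, where $\mathcal N$ is as in Lemma 3 with $\Gamma(s,s')=f(s,s')+\Gamma_s$.

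On the event $\{\inf_c\lim_Lu_c(\rho)=0\}$, use Lemma 2 and (5.2), and let $c\to\infty$. The probability that this event occurs and such a candidate exists tends to zero.

On the complementary event, Theorem 4 applies almost surely to the sequence $\rho$. It gives

$$\lim_L\sum_{i=0}^r2^ig_{2^i,\varepsilon/2}(\rho)\le C_*(r+1)^2K^{(3-D)_+/2},$$

with a finite random $C_*$ that does not depend on $r$. Apply Lemma 3, the conditional Markov inequality truncated at $1$, and (5.2), separately for each value of $D$. By dominated convergence, the probability that this event occurs and $2\mathcal N>K^{(3-D)_+/2+\varepsilon}/3$ tends to zero as $L\to\infty$ and then $r\to\infty$.

A candidate with $l=i-i_0\ge4$ supplies compatible pairs with $(l-2)n<a<ln$ and $|b|<(l+2)n\le3a$. These candidates are handled in the same way, with the paths exchanged, $\rho'$ in place of $\rho$, and the sets $-\Gamma(s',s)$. This proves (5.4).

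Now order the $K^2$ squares of side $n$ in $\Delta_{k+r}$ by a fixed rule that lists the candidates first, in decreasing order of $i+j$. Given $\Delta_{k+r}$ and $\mathcal D$, the rank $R$ of $\Delta_k$ determines $\Delta_k$. If $\Delta_k$ is a candidate, then $R\le\mathcal M$. Comparison with the distribution proportional to $1/i$ on $\{1,\dots,K^2\}$ gives $H(R)\le E\log R+\log(2r+1)$. Hence

$$\limsup_{r\to\infty}\limsup_L\frac1rH(\Delta_k\,|\,\Delta_{k+r},\mathcal D)\le\tfrac12E(3-D)_++C\varepsilon .$$

Use (3.1) and let $\varepsilon\to0$. □

LEMMA 5. *We have $\limsup_L\Xi(k)/k\le\alpha ED$.*

PROOF. Fix $\varepsilon>0$. Let $\Gamma_s$ be an affine subspace of least dimension with $\rho_s(\Gamma_s)>1-\varepsilon$, and let $D_s$ be its dimension. Almost surely $D_{s_0}\le D$ for large $L$, so $\limsup ED_{s_0}\le ED$.

Given $\Delta_k=[i_0,j_0]$, choose $(u,v)$ uniformly in $[i_0-1,j_0+1]$, independently of everything else. Put $a=u-U$, $b=v-V$ and $Y=S'_b-S_a$. The pair $(a,b)$ is independent of the paths, lies in the range of the sum in (5.3), and takes each value with probability at most $n^{-2}$. Given $\mathcal G=(\Delta_k,\omega,\omega',u,v)$, the states $s_a$ and $s'_b$ are known, and $Y$ determines $X$. Therefore

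$$H(X\,|\,\Delta_k,\omega,\omega')\le H(Y\,|\,\mathcal G).$$

Let $\ell=\lceil\log(1+|Y|)\rceil$. Since $Y$ has the law of $S_{b-a}$ and $b-a\le4n$, our assumption on the third term of (1.7) gives $E(\ell-\alpha k)_+=o(\Lambda)$. In particular, $H(\ell)=O(\log\Lambda)$.

To describe $Y$, first give $\ell$ and say whether $Y\in f(s_a,s'_b)+\Gamma_{s_a}$. By (5.3) this fails with probability at most $C\varepsilon+o(1)$. An affine subspace of dimension $j$ contains at most $2^{j(\ell+1)}$ lattice points of norm less than $2^\ell$, since it projects injectively onto some $j$ coordinates. Consequently,

$$H(Y\,|\,\mathcal G)\le\alpha k\,(ED_{s_a}+C\varepsilon)+o(\Lambda).$$

By stationarity, $ED_{s_a}=ED_{s_0}$. The lemma follows from (3.2), because $k\ge\Lambda/C$ and $\varepsilon$ is arbitrary. □

PROOF OF THEOREM 3. Lemmas 4 and 5 and (3.6) give

$$E\min\Big(2,\frac{D+1}2\Big)\le\alpha ED+3\kappa .$$

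Since $0\le D\le d$, this contradicts (4.1). □

**6. The stationary polymer.** Logarithms are natural from here on. We apply Theorem 3 to an equilibrium state, constructed by the usual averaging argument.

LEMMA 6. *There is a stationary sequence with $E\log(1+|\xi_1|)<\infty$ such that, for all $n\ge1$ and all $\varphi\ge0$,*

$$\mathcal E(n)+\frac\lambda2\sum_{j=2}^njP(S_j=0)+E\varphi(S_n)\le\log\big(z_nE_ne^{\varphi(S_n)}\big). \tag{6.1}$$

*On the left, $P$ and $E$ refer to the stationary sequence.*

PROOF. For a law $\pi$ on $n$ steps, let $\Phi_n(\pi)$ be its relative entropy with respect to $q^{\otimes n}$, plus $\lambda\int J_n\,d\pi$. This functional is nonnegative, convex and lower semicontinuous, and its level sets are tight. The Gibbs variational inequality states that, when $\Phi_n(\pi)<\infty$,

$$\int\varphi(S_n)\,d\pi-\Phi_n(\pi)\le\log\big(Z_nE_ne^{\varphi(S_n)}\big). \tag{6.2}$$

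Also, $\Phi_N(\pi)$ is at least the sum of the corresponding functionals of the marginals of $\pi$ on disjoint blocks of consecutive steps.

We have $\Phi_N(P_N)=-\log Z_N\le-N\log\mu$. Let $\pi_{N,n}$ be the average of the $P_N$-laws of $(\xi_{i+1},\dots,\xi_{i+n})$ over $0\le i\le N-n$. Sorting the values of $i$ by residue modulo $n$ gives

$$\Phi_n(\pi_{N,n})\le-\frac{nN}{N-n+1}\log\mu .$$

Along a subsequence of $N$, the laws $\pi_{N,n}$ therefore converge, for every $n$, to the marginals $\pi_n$ of a stationary sequence. By lower semicontinuity and (6.2),

$$-\log Z_n\le\Phi_n(\pi_n)\le-n\log\mu .$$

Since $\pi_1$ has finite relative entropy and $q$ has a moment of positive order, $E\log(1+|\xi_1|)<\infty$. Hence $H(\xi_1)$ and $E\log q(\xi_1)$ are finite, and

$$\Phi_n(\pi_n)=-H(\xi_1,\dots,\xi_n)-nE\log q(\xi_1)+\lambda\sum_{j=1}^n(n+1-j)P(S_j=0).$$

Dividing by $n$ and letting $n\to\infty$ gives

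$$-\log\mu=-h-E\log q(\xi_1)+\lambda\sum_{j\ge1}P(S_j=0).$$

Therefore

$$-\Phi_n(\pi_n)-n\log\mu=\mathcal E(n)+\lambda\sum_{j\ge1}\min(j-1,n)P(S_j=0).$$

Substituting this in (6.2) proves (6.1). When $\lambda=\infty$, all the probabilities $P(S_j=0)$, $j\geq1$, vanish and the terms containing them are absent. □

PROOF OF THEOREM 1. Take $\varphi(x)=\log(1+|x|^p/n^{p\alpha})$ in (6.1), and note that

$$\log(1+t)\le\log2+p^{-1}\log(1+t^p),\qquad t\ge0.$$

If (1.4) fails at $n=L$, then the left-hand side of (1.7) is at most

$$(1+2/\lambda+1/p)\,\varepsilon\log L+\log2 .$$

For small $\varepsilon$ and large $L$, this contradicts Theorem 3.

For the second assertion, suppose that $\sum_{m\le n}z_m<n^{1+\varepsilon}$, where $\varepsilon\le1$. Then $z_m\le n^2$ for all $m\le n$, and $z_L\le2n^\varepsilon$ for some $L\in[n/2,n]$. By (6.1) with $\varphi=0$, the first two terms of (1.7) add up to at most $(1+2/\lambda)\log(2n^\varepsilon)$. With $\varphi$ as above, the third is at most $(2/p)\log n+O(1)$. If $p$ is large and $\varepsilon$ is small, this contradicts Theorem 3 for all large $n$. □

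**7. Stable steps.** One long jump separates two polymers completely. This converts a bound on their size into a bound on $z_n$.

LEMMA 7. *Suppose that $q(|x|>r)\ge r^{-\beta}/C$ for $r\ge1$, and that $E_n(S_n^*)^p\le n^{p/\beta+o(1)}$ for some $p>0$. Then $z_n=n^{o(1)}$.*

PROOF. By Markov's inequality there is $r_n=n^{1/\beta+o(1)}$ such that $P_i(S_i^*\le r_n)\ge1/2$ for all $i\le n$. Take two paths of lengths $i,j\le n$, each staying within distance $r_n$ of its starting point, and join them by a step of length greater than $3r_n$. The two pieces are disjoint, so their self-intersection local times add. They can be recovered from the joined path, which has exactly one step longer than $2r_n$. Writing $\chi_n=\sum_{i=0}^nz_i$, we obtain

$$\chi_{2n+1}\ge\frac{q(|x|>3r_n)}{4\mu}\,\chi_n^2\ge n^{-1-o(1)}\chi_n^2. \tag{7.1}$$

Fix $\eta>0$ and put $y_n=\chi_n/n^{1+\eta}$. By (7.1), $y_{2n+1}\ge y_n^2$ for all large $n$. If $y_n>1$ for one such $n$, iteration shows that $\chi_n$ grows exponentially along a subsequence. This is impossible because $z_n^{1/n}\to1$. Hence $\chi_n\le n^{1+\eta}$ for large $n$.

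It follows that fewer than $n/2$ indices $i\le n$ have $z_i>2n^\eta$. So for some $i$, both $z_i$ and $z_{n-i}$ are at most $2n^\eta$, and

$$1\le z_n\le z_iz_{n-i}\le4n^{2\eta}.$$

Since $\eta$ is arbitrary, the lemma follows. □

PROOF OF THEOREM 2. If (1.6) fails, then $E_n(S_n^*)^p\le n^{p/\beta+o(1)}$, and Lemma 7 gives $z_n=n^{o(1)}$. The assumptions on $d$ and $\beta$ say that $1/\beta<\nu_d$. For $\alpha\in(1/\beta,\nu_d)$, the left-hand side of (1.4) is then $n^{o(1)}$, contrary to Theorem 1. □
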